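\documentclass[11pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{exa}[dfn]{Example}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\Lambda}
\newcommand{\Spp}{\mathit{Sp}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\GW}{\mathit{GW}}
\newcommand{\Spin}{\mathit{Spin}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\zz}{\mathcal{Z}}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Finiteness properties of symplectic, orthogonal and unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symplectic and the split orthogonal groups over
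$\z[t_1,\dots,t_d]$ are of type $F_m$ when the rank is large compared with
$m$ and $d$. This comes from a criterion for unitary groups over any form ring
that is finite over a finitely generated central subring, together with a
homotopy invariance theorem for hermitian $K$-theory in which $2$ need not be
invertible.
\end{abstract}

\maketitle

A group is of type $F_m$ if it has a classifying space with finite
$m$-skeleton. Over a ring of algebraic integers the classical groups have this
property for every $m$ \cite{bs}. The aim of this paper is to decide what
happens in large rank over rings of higher dimension, and first of all for
$\Spp_{2n}(\z[t_1,\dots,t_d])$ and $O_{2n}(\z[t_1,\dots,t_d])$.

These groups are finitely generated for $n\ge3$ \cite{gmv, st}. Rehmann and
Soul\'e \cite{rs} reduced their finite presentation to a question about an
unstable $K_2$. The higher properties are understood over $\mathbb F_q[t]$, by
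the work of Abramenko \cite{ab} and of Bux, K\"ohl and Witzel \cite{bkw}, and
Bux, Mohammadi and Wortman \cite{bmw} found an obstruction over $\z[t]$. All
these higher results use an action on a building. As far as we know, for
$d\ge2$ and $n\ge2$ the property $F_3$ was open in every case. We establish
$F_m$ for all $m$ and $d$, once $n$ is large (Theorem \ref{poly}). More
generally, we show that in large rank the only obstruction to $F_m$ for a
unitary group is that one of the first $m$ hermitian $K$-groups may fail to be
finitely generated (Theorem \ref{main}).

We pass from $F_j$ to $F_{j+1}$ as follows. By the connectivity theorem of
Mirzaii and van der Kallen \cite{mvdk}, all but finitely many of the missing
cells come from a unitary group of smaller rank. We show that, after finitely
many cells have been added, the large group acts trivially on the remaining
ones, so that homology detects them. For this we make certain unipotent
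radicals of type $F_m$ by letting units of a finite ring extension act on them.
The use of such units goes back to Baumslag \cite{bau} and, in higher degrees,
to Groves and Kochloukova \cite{gk}. They play the part that scalars play in
\cite{ns}. Our radicals are not abelian, which is the reason for section 2.
Finally we prove that the hermitian $K$-groups of $\z[t_1,\dots,t_d]$ are
finitely generated. If $2$ were invertible this would follow from Karoubi's
homotopy invariance \cite{kar}. Over $\z$ it needs an argument by algebraic
surgery, which is given in section 5.

\section{Unitary groups and hyperbolic frames}

Let $R$ be a ring with involution $r\mapsto\bar r$, and let $\ep$ be a central
element with $\ep\bar\ep=1$. We fix a form parameter $\lam$, that is, an
additive subgroup with
\[
\{r-\ep\bar r: r\in R\}\subseteq\lam\subseteq\{r\in R: r+\ep\bar r=0\}
\]
and $\bar r\lam r\subseteq\lam$ for all $r$. The conjugate transpose of a
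matrix $X$ is written $X^*$. Let $\Phi$ be the $2n\times2n$ matrix with $1$ in
the places $(2i-1,2i)$ and $0$ elsewhere, and put $\Psi=\Phi+\ep\Phi^*$. The
{\it unitary group} $G_n=U^\ep_{2n}(R,\lam)$ consists of the automorphisms of
$R^{2n}$ that preserve both $h(v,w)=v^*\Psi w$ and $q(v)=v^*\Phi v$ mod $\lam$.
Thus $R^{2n}$ is an orthogonal sum of $n$ hyperbolic planes. Let $E_n$ be the
elementary subgroup of $G_n$. Each of its standard generators involves one or
two of these planes.

Put $G_\infty=\bigcup G_n$ and $\KU_i(R)=\pi_i(BG_\infty^+)$ for $i\ge1$. Since
$BG_\infty^+$ is an $H$-space, the groups $\KU_1(R),\dots,\KU_m(R)$ are finitely
generated if and only if the integral homology groups
$H_1(G_\infty),\dots,H_m(G_\infty)$ are.

\begin{exa}\label{cases}
Let $R$ be commutative, with the trivial involution. For $\ep=-1$ and $\lam=R$
we get $G_n=\Spp_{2n}(R)$. For $\ep=1$ and $\lam=0$ we get the split
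orthogonal group $G_n=O_{2n}(R)$.
\end{exa}

Throughout the paper we assume that {\it $R$ is finitely generated as a module
over a finitely generated subring of its centre}. This includes all finitely
generated commutative rings, and the integral group rings of finitely generated
virtually abelian groups.

\begin{lem}\label{centre}
For some $d\ge1$ there is a homomorphism from $C=\z[t_1,\dots,t_d]$ to the
centre of $R$, with image fixed by the involution, which makes $R$ a finitely
generated $C$-module.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_r$ generate a central subring over which $R$ is finite. Send
the variables to the elements $z_i+\bar z_i$ and $z_i\bar z_i$. Every $z_i$ is
integral over the image.
\end{proof}

A {\it hyperbolic $k$-frame} is an isometric embedding of $R^{2k}$ in $R^{2n}$.
Let $W_n$ be the semi-simplicial set whose $p$-simplices are the hyperbolic
$(p+1)$-frames. Its faces are obtained by omitting planes.

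\begin{thm}[Mirzaii--van der Kallen]\label{mvdk}
There is an integer $u\ge1$, the unitary stable rank of $R$, with the following
properties.
\par {\rm (i)} $E_n$ is transitive on hyperbolic $k$-frames if $n\ge u+k$.
\par {\rm (ii)} $W_n$ is $j$-connected if $n\ge 2j+u+4$.
\par {\rm (iii)} $H_j(G_n)\to H_j(G_\infty)$ is bijective if $n\ge2j+u+4$.
\end{thm}
\begin{proof}
See \cite[2.5, 3.1, 3.4 and 4.1]{mvdk}.
\end{proof}

We say that a space has {\it finite $m$-type} if it is homotopy equivalent to a
CW complex with finite $m$-skeleton. We use two standard facts, for which see
\cite[Chap. 6, 7]{geo}. First, a group $\Gamma$ is of type $F_m$ if some space
of finite $m$-type admits an $m$-connected map to $B\Gamma$. Second, suppose
that $Y$ is built by attaching, for $p=0,1,\dots$ in turn, finitely many pieces
$\Delta^p\times Y_\alpha$ along $\partial\Delta^p\times Y_\alpha$. Up to
homotopy we may replace each $Y_\alpha$ by any CW model. In particular $Y$ has
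finite $m$-type if every such $Y_\alpha$ has finite $(m-p)$-type.

\section{Labelled complexes}

\begin{dfn}
Let $I$ be a set of $r$ integers, called colours. Suppose given nonempty sets
$U_i$, abelian groups $Z_{ij}=Z_{ji}$ for $i\ne j$, and functions
$\gamma_{ij}:U_i\times U_j\to Z_{ij}$ for $i<j$. A vertex of colour $i$ is a
triple $(i,x,(w_j)_{j\ne i})$ with $x\in U_i$ and $w_j\in Z_{ij}$. Two vertices
$(i,x,w)$ and $(j,x',w')$ with $i<j$ are adjacent if
\[
w_j-w'_i=\gamma_{ij}(x,x').
\]
Vertices of the same colour are never adjacent. The resulting flag complex is
called a {\it labelled complex} with $r$ colours.
\end{dfn}

Put $\kappa(r)=\lceil r/2\rceil-2$. As usual, $(-1)$-connected means nonempty,
and $(-2)$-connected is no condition. The proof below follows the pattern of
the connectivity arguments for hyperbolic frames in \cite{ch, mvdk}.

\begin{lem}\label{label}
A labelled complex $X$ with $r$ colours is $\kappa(r)$-connected.
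\end{lem}
\begin{proof}
We use induction on $r$, the cases $r\le1$ being clear. Let the colours be
$1,\dots,r$. If a vertex $(i,x,w)$ is adjacent to a given vertex of colour $j$,
then its label $w_j$ is determined by $x$, and there is no other constraint.
So the link of a vertex is a labelled complex with $r-1$ colours.

Let $X'$ be the full subcomplex on the colours $1,\dots,r-1$. Choose a vertex
$v$ of colour $r$ and let $Y\subseteq X'$ be its link. Let $\sigma$ be a
$p$-simplex of $X'$ with no vertex in $Y$, and let $Y_\sigma$ be the
intersection of $Y$ with the link of $\sigma$. By the same observation,
$Y_\sigma$ is a labelled complex with $r-p-2$ colours. We obtain $X'$ from $Y$
by attaching the contractible complexes $\sigma*Y_\sigma$ along
$\partial\sigma*Y_\sigma$, in order of increasing $p$. By induction
$\partial\sigma*Y_\sigma$ is $(p+\kappa(r-p-2))$-connected, and
\[
p+\kappa(r-p-2)\ge\kappa(r-2)=\kappa(r)-1 .
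\]
Hence the pair $(X',Y)$ is $\kappa(r)$-connected, and so is the complex
$X'\cup(v*Y)$. The other vertices of colour $r$ are attached along their links.
These are $\kappa(r-1)$-connected, and $\kappa(r-1)\ge\kappa(r)-1$. Therefore
$X$ is $\kappa(r)$-connected.
\end{proof}

For a free abelian group $L$, let $\Gamma^2L$ be the group of symmetric tensors
in $L\otimes L$. Unmarked tensor products are over $\z$.

\begin{dfn}
A functor $N$ from free abelian groups to groups is {\it standard} if it has
the following form. We have $N(L)=L^k\times Z(L)$, where $Z(L)$ is the direct
sum of $L^k\otimes L^k$ and of finitely many copies of $L\otimes L$ and
$\Gamma^2L$. The product is
\[
(x,z)(x',z')=(x+x',\ z+z'+x\otimes x').
\]
\end{dfn}

If $N$ is standard, then so is $L\mapsto N(\z^l\otimes L)$. The group $N(\z)$
is finitely generated and nilpotent, hence of type $F_m$ for all $m$.

\begin{lem}\label{cube}
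Let $N$ be standard and let $L=L_*\oplus L_0\oplus\dots\oplus L_s$, with
$s\ge2m$. For $I\subseteq\{0,\dots,s\}$ put
$N_I=N(L_*\oplus\bigoplus_{i\notin I}L_i)$. Then the map
\[
\hocolim_{I\ne\emptyset}BN_I\longrightarrow BN(L)
\]
is $m$-connected.
\end{lem}
\begin{proof}
Write $N_i=N_{\{i\}}$, so that $N_I=\bigcap_{i\in I}N_i$. The homotopy fibre of
the map is the simplicial complex $X$ whose vertices are the cosets $gN_i$, a
set of cosets being a simplex when they have a common element.

Write $x\in L^k$ as $x_*+\sum x_i$. There is a decomposition
$Z(L)=\bigoplus Z_J$ over the subsets $J\subseteq\{0,\dots,s\}$ with
$|J|\le2$, where $J$ records which of $L_0,\dots,L_s$ occur in a tensor. The
subgroup $N_i$ is given by $x_i=0$ and $z_J=0$ for all $J\ni i$. The coset
$(x,z)N_i$ has a unique representative $(x_i,w^i)$ with $w^i_J=0$ for
$J\not\ni i$, and
\[
w^i_J=\bigl(z-x\otimes(x-x_i)\bigr)_J\qquad\text{for }J\ni i .
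\]
In particular $w^i_{\{i,j\}}=z_{\{i,j\}}-x_i\otimes x_j$. So if a coset of
$N_i$ meets a coset of $N_j$, then
\[
w^i_{\{i,j\}}-w^j_{\{i,j\}}=x_j\otimes x_i-x_i\otimes x_j .
\]
Conversely, let cosets of $N_i$, for $i\in I$, satisfy these equations in
pairs. Put $x=\sum_{i\in I}x_i$. We can then solve for the components $z_J$
with $J\cap I\neq\emptyset$, and we get a common element. Thus $X$ is a
labelled complex with $s+1$ colours, with $U_i=L_i^k\times Z_{\{i\}}$. By
Lemma \ref{label} it is $(m-1)$-connected.
\end{proof}

\section{Heisenberg groups and units}

In this section we fix $m\ge1$, $d\ge1$ and $s\ge2m$. Define monic polynomials
in $\z[y]$ by $f_1=y$ and $f_{i+1}=f_1\cdots f_i+1$. They are pairwise
comaximal. Put
\[
f=f_1\cdots f_s,\qquad \delta=1+\deg f,\qquad A_1=\z[y,1/f].
\]
With $t=y+1/f$ we have $A_1=\z[t][y]/((y-t)f+1)$, so $A_1$ is a free
$\z[t]$-module of rank $\delta$. Let $Q_1\cong\z^s$ be the group of units
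generated by $f_1,\dots,f_s$, and put
\[
A=A_1^{\otimes d},\qquad Q=Q_1^d\subseteq A^\times .
\]
Then $A$ is free of rank $\delta^d$ over $C=\z[t_1,\dots,t_d]$. It is also free
as an abelian group.

We filter $A_1$ by pole orders, much as in the study of Borel subgroups over
function fields \cite{bux}.

\begin{prp}\label{standard}
If $N$ is a standard functor, then $N(A)\rtimes Q$ is of type $F_m$.
\end{prp}
\begin{proof}
We prove by induction on $e\ge0$ that $N(A_1^{\otimes e})\rtimes Q_1^e$ is of
type $F_m$ for all standard $N$. This holds for $e=0$. Let $e\ge1$, and put
$L'=A_1^{\otimes(e-1)}$ and $Q'=Q_1^{e-1}$.

For $D=(n_0,\dots,n_s)\in\z^{s+1}$ put $|D|=n_0+\sum_{i\ge1}n_i\deg f_i$. Let
$\dd$ be the set of all $D$ with $|D|\ge0$, ordered coordinatewise. For
$D\in\dd$ define
\[
L(D)=\{g\,f_1^{-n_1}\cdots f_s^{-n_s}: g\in\z[y],\ \deg g\le|D|\},\qquad
N_D=N(L(D)\otimes L').
\]
The $L(D)$ form a directed system of free abelian groups of finite rank, with
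union $A_1$. Let $e_0,\dots,e_s$ be the basis of $\z^{s+1}$. We have
$f_iL(D)=L(D-e_i+(\deg f_i)e_0)$. In this way $Q_1$ acts freely on $\dd$, and
its orbits are the level sets of $|\cdot|$. Put
\[
Y_l=\hocolim_{D\in\dd,\ |D|\le l}BN_D .
\]
The group $Q_1\times Q'$ acts on $Y_l$, and $\bigcup_l Y_l$ maps to
$BN(A_1\otimes L')$ by an equivariant weak equivalence.

We claim that $Y_l\to Y_{l+1}$ is $m$-connected for $l\ge\delta$. It is a
homotopy pushout of the maps
\[
\hocolim_{D'<D}BN_{D'}\longrightarrow BN_D,\qquad |D|=l+1 .
\]
Write $e_I=\sum_{i\in I}e_i$. The elements $D-e_I$ with $I\ne\emptyset$ lie in
$\dd$, and above each $D'<D$ there is a least one among them. So they form a
homotopy cofinal subposet. Now send an element of $L(D)$ with numerator $g$ to
the coefficient of $y^{|D|}$ in $g$ and to the residues of $g$ modulo the
$f_i$. By the Chinese remainder theorem this is a surjection
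\[
L(D)\longrightarrow\z\oplus\bigoplus_{i=1}^s\z[y]/(f_i).
\]
The target is free, and $L(D-e_I)$ is the subgroup on which the components
indexed by $I$ vanish. Hence there is a splitting
$L(D)=L_*\oplus L_0\oplus\dots\oplus L_s$ with
$L(D-e_I)=L_*\oplus\bigoplus_{i\notin I}L_i$. Tensor it with $L'$ and apply
Lemma \ref{cube}. This proves the claim.

It follows that the homotopy orbit space of $Y_\delta$ under $Q_1\times Q'$ has
an $m$-connected map to $B(N(A_1\otimes L')\rtimes(Q_1\times Q'))$. There are
only finitely many $Q_1$-orbits of chains in $\{D\in\dd:|D|\le\delta\}$, and
they are free. So this orbit space is built from finitely many pieces
$\Delta^p\times B(N_D\rtimes Q')$. The functor $N(L(D)\otimes-)$ is standard,
so each $N_D\rtimes Q'$ is of type $F_m$ by induction. The proposition follows.
\end{proof}

Let $S=\Gamma^2A$, the subring of symmetric elements of $A\otimes A$. It is
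spanned additively by the elements $\alpha\otimes\alpha$. By Noether's theorem
on invariants of finite groups, $S$ is noetherian and $A\otimes A$ is a finite
$S$-module.

\begin{dfn}
A {\it Heisenberg datum} consists of a finitely generated $A$-module $M$, a
finitely generated $S$-module $Z$ and an $S$-linear map
$\beta:M\otimes M\to Z$. Its group is $M\times Z$, with the product
\[
(x,z)(x',z')=(x+x',\ z+z'+\beta(x\otimes x')).
\]
An element $\alpha\in Q$ acts on this group by
$(x,z)\mapsto(\alpha x,(\alpha\otimes\alpha)z)$.
\end{dfn}

\begin{thm}\label{heis}
If $H$ is the group of a Heisenberg datum, then $H\rtimes Q$ is of type $F_m$.
\end{thm}
\begin{proof}
We show by induction on $j\le m$ that all such groups are of type $F_j$. For
$j=0$ there is nothing to show. Choose surjections $M_0=A^k\to M$ and
$S^l\to Z$. Put $Z_0=(M_0\otimes M_0)\oplus S^l$ and map its first summand to
$Z$ by way of $\beta$. With the inclusion $M_0\otimes M_0\to Z_0$ this is a
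Heisenberg datum. Its group $H_0$ maps $Q$-equivariantly onto $H$, and
$H_0=N(A)$ for a standard functor $N$.

Let $H_p$ be the $(p+1)$-fold fibre product of $H_0$ over $H$. Since $A$ and
$S$ are noetherian, $H_p$ is again the group of a Heisenberg datum. As
$H_0\to H$ is onto, the spaces $B(H_p\rtimes Q)$ form the \v{C}ech nerve of
$B(H_0\rtimes Q)\to B(H\rtimes Q)$. Hence $B(H\rtimes Q)$ is built, up to
homotopy, from one piece $\Delta^p\times B(H_p\rtimes Q)$ for each $p\geq0$.
The group $H_0\rtimes Q$ is of type $F_m$ by Proposition \ref{standard}, and
the others are of type $F_{j-1}$ by induction. So $H\rtimes Q$ is of type
$F_j$.
\end{proof}

\section{Adding cells to classifying spaces}

We return to the unitary groups. In $G_{a+b}$ we let $G_a$ act on the first $a$
planes, and we write $G_b'$ for the copy of $G_b$ acting on the last $b$
planes.

\begin{prp}\label{gen}
For every $m\ge1$ there is an integer $b$ with the following property. Let
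$a\ge u$ and $n=a+b$, and assume that $H_1(G_n)$ is finitely generated. Then
there are finitely many groups $P_i$ of type $F_m$, with actions of $G_a$, and
homomorphisms $P_i\rtimes G_a\to G_n$ extending the inclusion of $G_a$, such
that the images of the $P_i$ generate $G_n$.
\end{prp}
\begin{proof}
Take $C$ as in Lemma \ref{centre}. Take $A$ and $Q$ as in section 3, with $s$
so large that $b=\delta^d\ge u$. Write the vectors of $R^{2n}$ as $(v,x,y)$,
where $v\in R^{2a}$ and where $x,y\in R^b$ collect the odd and the even
coordinates of the last $b$ planes. Below, $\Phi$ and $\Psi$ have size $2a$, so
that $q(v,x,y)=v^*\Phi v+x^*y$. Let $M$ be the group of $2a\times b$ matrices
over $R$, and put
\[
\zz=\{Z\in M_b(R): Z+\ep Z^*=0,\ x^*Zx\in\lam\text{ for all }x\in R^b\}.
\]
For $X\in M$ and $Z\in M_b(R)$ define
\[
\tau(X,Z)(v,x,y)=\bigl(v+Xx,\ x,\ y-X^*\Psi v+(Z-X^*\Phi X)x\bigr).
\]
This map changes the sesquilinear form $v^*\Phi v'+x^*y'$ by adding
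\[
v^*\Phi Xx'-\ep\,x^*X^*\Phi^*v'+x^*Zx' .
\]
Hence it lies in $G_n$ exactly when $Z\in\zz$. Any element of $G_n$ of the
shape $(v,x,y)\mapsto(v+Xx,x,y+Uv+Yx)$ has $U=-X^*\Psi$, because it preserves
$h$. So the $\tau(X,Z)$ with $Z\in\zz$ are all the elements of this shape. They
form a subgroup $H^+$ that is normalized by $G_a$. Composition gives
\begin{gather*}
\tau(X,Z)\tau(X',Z')=\tau\bigl(X+X',\ Z+Z'+\beta(X\otimes X')\bigr),\\
\beta(X\otimes X')=X'^*\Phi X-\ep\,X^*\Phi^*X'.
\end{gather*}

A $C$-basis of $A$ gives a homomorphism $A\to M_b(C)\to M_b(R)$. The matrices
in its image have central entries fixed by the involution. Let $\alpha\in A$
act on $M$ by $X\mapsto X\alpha^T$, and let $\alpha\otimes\alpha'$ act on
$M_b(R)$ by $Z\mapsto\alpha Z\alpha'^T$. Both modules are finitely generated,
since $R$ is finite over $C$. The elements $\alpha\otimes\alpha$ preserve $\zz$
and commute with $\beta$. Therefore $\zz$ is a finitely generated $S$-module,
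and $(M,\zz,\beta)$ is a Heisenberg datum with group $H^+$.

For $\alpha\in Q$, the map $(v,x,y)\mapsto(v,(\alpha^T)^{-1}x,\alpha y)$ lies
in $G_b'$, and it conjugates $\tau(X,Z)$ to
$\tau(X\alpha^T,\alpha Z\alpha^T)$. Put $P_1=H^+\rtimes Q$. This group is of
type $F_m$ by Theorem \ref{heis}, and we have a homomorphism
$P_1\rtimes G_a\to G_n$. Conjugating by the element
$(v,x,y)\mapsto(v,\bar\ep y,x)$ of $G_b'$, we get a second subgroup $H^-$ and a
second such group $P_2$.

Let $E$ be the subgroup generated by $H^+$ and $H^-$. It contains the
elementary generators that involve one of the first $a$ planes together with
one of the last $b$ planes. It also contains those that involve only one of the
last $b$ planes. Products of three generators of the first kind interchange, up
to sign, any of the first $a$ planes with any of the last $b$. Conjugating by
these interchanges we obtain all other elementary generators, so
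$E_n\subseteq E$. Since $a,b\ge u$, Theorem \ref{mvdk}(i) gives
$G_n=EG_a=EG_b'$. As $G_a$ normalizes $E$, the subgroup $E$ is normal. The
commuting groups $G_a$ and $G_b'$ both map onto $G_n/E$. So $G_n/E$ is abelian,
and hence finitely generated. Choose finitely many elements of $G_b'$ that
generate it. For each of them take a further group $P_i=\z$, with trivial
action of $G_a$, whose generator maps to that element.
\end{proof}

For a map $K\to BG$ from a connected complex, and a fixed $j\ge1$, we write
\[
\Pi(K)=\ker(\pi_jK\to\pi_jBG).
\]
The group $\pi_1K$ acts on $\Pi(K)$. For $j=1$ the action is by conjugation.

\begin{lem}\label{cells}
Let $j\ge1$. Assume that $G_l$ is of type $F_j$ for all $l\ge l_0$, and let
\[
n\ge a\ge\max\{l_0+j+1,\ 2j+u+4\}.
\]
Choose a model of $BG_a$ with finite $j$-skeleton $K_a$. Then $K_a\to BG_n$
extends to a $j$-connected map $K\to BG_n$ from a finite complex, such that
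$\Pi(K)$ is generated by the $\pi_1K$-translates of the image of $\Pi(K_a)$.
\end{lem}
\begin{proof}
Let $l>a$. By Theorem \ref{mvdk}(ii), the homotopy orbit space of $G_l$ on the
$(j+1)$-skeleton of $W_l$ has a $(j+1)$-connected map to $BG_l$. By Theorem
\ref{mvdk}(i), it is obtained from $BG_{l-1}$ by attaching one piece
$\Delta^p\times BG_{l-p-1}$ for each $p=1,\dots,j+1$. These groups
$G_{l-p-1}$ are of type $F_j$. So we can attach finitely many cells of
dimension at most $j+1$ to $BG_{l-1}$ and get a $(j+1)$-connected map to
$BG_l$.

The attaching maps of such cells lift, up to homotopy, along any
$(j+1)$-connected map. By induction on $l$ we therefore get a $(j+1)$-connected
map $Y\to BG_n$, where $Y$ is $BG_a$ with finitely many cells of dimension at
most $j+1$ attached. We may take the attaching maps to be cellular. Let $K$ be
the union of $K_a$ and these cells. Then $Y$ is obtained from $K$ by attaching
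the cells of $BG_a$ of dimension at least $j+1$. Hence $K\to BG_n$ is
$j$-connected. Moreover $\Pi(K)=\ker(\pi_jK\to\pi_jY)$ is generated by the
translates of the attaching maps of the $(j+1)$-cells of $BG_a$, and these come
from $\Pi(K_a)$.
\end{proof}

\begin{thm}\label{step}
Let $j\ge1$. Assume that $G_n$ is of type $F_j$ for all large $n$, and that
$H_{j+1}(G_\infty)$ is finitely generated. Then $G_n$ is of type $F_{j+1}$ for
all large $n$.
\end{thm}
\begin{proof}
Take $b$ from Proposition \ref{gen} with $m=j+1$. Let $a$ be any sufficiently
large integer and put $n=a+b$. Let $K_a$ and $K$ be as in Lemma \ref{cells}.
We shall attach finitely many $(j+1)$-cells to $K$ along elements of $\Pi(K)$.
Such a modification preserves the conclusions of that lemma.

Let $P$ be one of the groups $P_i$. Pull back the fibration
$B(P\rtimes G_a)\to BG_a$ to $K_a$. This gives a fibration $V\to K_a$ with
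fibre $BP$ and with a section, and a map $V\to BG_n$. The subgroup $P$ of
$\pi_1V$ fixes the image of $\Pi(K_a)$ in $\pi_jV$. Indeed, for $j\ge2$ the map
$\pi_jV\to\pi_jK_a$ is injective, and $P$ maps trivially to $\pi_1K_a$. For
$j=1$ we have $\pi_1V=P\rtimes\pi_1K_a$, and $\Pi(K_a)$ acts trivially on $P$.

Since $K_a$ is finite and $P$ is of type $F_{j+1}$, the space $V$ has finite
$(j+1)$-type. Using a mapping cylinder of the section, choose a model whose
$(j+1)$-skeleton $V'$ is finite and contains $K_a$. As $K\to BG_n$ is
$j$-connected, the $j$-skeleton of $V'$ lifts to $K$, up to homotopy relative
to $K_a$. For each $(j+1)$-cell of $V'$, attach a cell to $K$ along the image
of its attaching map. The lift then extends to $V'\to K$. Now the image of $P$
in $\pi_1K$ fixes the image of $\Pi(K_a)$ in $\Pi(K)$. We do this for each of
the finitely many $P_i$.

The images of the $P_i$ generate $G_n$. If $j\ge2$, then $\pi_1K=G_n$, so they
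generate $\pi_1K$. If $j=1$, each of the finitely many generators of $\pi_1K$
agrees modulo $\Pi(K)$ with a word in these images. We attach $2$-cells to turn
these congruences into equalities. In both cases $\pi_1K$ now fixes the image
of $\Pi(K_a)$, and so it acts trivially on $\Pi(K)$.

We have $\Pi(K)=\pi_{j+1}(BG_n,K)$. Since the action is trivial, the relative
Hurewicz theorem identifies this group with $H_{j+1}(BG_n,K)$. In the exact
sequence
\[
H_{j+1}(G_n)\to H_{j+1}(BG_n,K)\to H_j(K)
\]
the outer terms are finitely generated, the first by Theorem \ref{mvdk}(iii).
So finitely many $(j+1)$-cells kill $\Pi(K)$. The result is a finite complex
with a $(j+1)$-connected map to $BG_n$.
\end{proof}

\section{Homotopy invariance}

In this section $R$ is a finitely generated regular commutative ring, and we
are in one of the two cases of Example \ref{cases}. We put $c=0$ in the
symplectic case and $c=1$ in the orthogonal case. We assume
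\[
(*)\qquad\text{either $2=0$ in $R$, or $2$ is not a zero divisor and $R/2R$ is
regular.}
\]
Here $R/2R$ may be zero. If $R$ satisfies $(*)$, then so does $R[t]$.

We use the language of \cite{cdh2, cdh3}, with homological grading. Let $R_\ep$
be $R$ with the group $C_2$ acting by $\ep$, and let $\mathbb D$ be the duality
$\hom_R(-,R_\ep)$ on perfect complexes. The symmetric Poincar\'e structure is
$\pp^s(X)=\hom_R(X,\mathbb DX)^{hC_2}$. Let $\pp$ be the genuine even structure
if $c=0$, and the genuine quadratic structure if $c=1$. It has the same duality
as $\pp^s$, and by its definition there is a fibre sequence
\[
\pp(X)\to\pp^s(X)\to\hom_R(X,Y),\qquad Y=\tau_{\le c}\bigl(R_\ep^{tC_2}\bigr).
\]
The homotopy groups of $R_\ep^{tC_2}$ are the Tate cohomology groups of $C_2$
with coefficients in $R_\ep$, on which $r\in R$ acts as multiplication by
$r^2$. An element of $L_i(R,\pp)$ is represented by a Poincar\'e object
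$(X,\varphi)$ with $\varphi\in\pi_i\pp(X)$. It is zero exactly when
$(X,\varphi)$ has a Lagrangian. The same holds for $\pp^s$.

\begin{thm}\label{quoted}
{\rm (i)} For $i\ge1$ we have $\KU_i(R)\cong\pi_i\GW(R,\pp)$.
\par {\rm (ii)} There is a natural fibre sequence
$K(R)_{hC_2}\to\GW(R,\pp)\to L(R,\pp)$, and likewise for $\pp^s$.
\par {\rm (iii)} The map $L(R,\pp^s)\to L(R[t],\pp^s)$ is an equivalence.
\end{thm}
\begin{proof}
Part (i) is the comparison theorem of Hebestreit and Steimle \cite{hs}, and
(ii) is the main theorem of \cite{cdh2}. Calm\`es, Harpaz and Nardin \cite{chn}
prove that symmetric Grothendieck--Witt theory is homotopy invariant for regular
noetherian rings of finite dimension. Together with (ii) and the homotopy
invariance of $K$-theory this gives (iii). Note that the sign $\ep$ only shifts
the symmetric $L$-groups by two degrees.
\end{proof}

In \cite{cdh3} the groups $L_i(R,\pp)$ and $L_i(R,\pp^s)$ are compared for $i$
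above a bound that grows with the dimension of $R$. We need low degrees as
well. We use the same technique, Ranicki's algebraic surgery, but we replace
the hypothesis on the dimension by the following lemma.

\begin{lem}\label{amp}
Every truncation $\tau_{\ge-l}Y$ is equivalent to a finite complex of finitely
generated projective $R$-modules in degrees at most $c$.
\end{lem}
\begin{proof}
Let $F$ be $R/2R$ with $r$ acting as $r^2$. Since $R/2R$ is regular and
finitely generated, $F$ is a finitely generated projective $R/2R$-module, by
Kunz's theorem. If $2=0$, all nonzero homotopy groups of $Y$ are equal to $F$.
They are projective and lie in degrees at most $c$. Otherwise $F$ has
projective dimension at most $1$ over $R$, and the homotopy groups of $Y$ are
$F$ in the degrees $c-1,c-3,\dots$ and zero elsewhere. In both cases the lemma
follows by induction along the Postnikov tower.
\end{proof}

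\begin{prp}\label{inj}
The map $L_i(R,\pp)\to L_i(R,\pp^s)$ is injective for $i\ge2c$.
\end{prp}
\begin{proof}
Let $(X,\varphi)$ represent an element of the kernel. It has a Lagrangian for
$\pp^s$. This consists of a map $J\to X$ and a nullhomotopy of $\varphi|_J$ in
$\pp^s(J)$, subject to a condition of nondegeneracy. The obstruction to lifting
the nullhomotopy to $\pp(J)$ is an element
\[
o\in\pi_{i+1}\hom_R(J,Y).
\]
It is natural for maps over $X$. Since $J$ is bounded below, the map
$o:J\to\Sigma^{-i-1}Y$ factors through a map $J\to P$, where
$P=\Sigma^{-i-1}\tau_{\ge-l}Y$ for some $l$. Put $T=\Sigma^{-i-1}\mathbb DP$.
By Lemma \ref{amp}, $T$ is a finite complex of projective modules in degrees at
least $-c$. Therefore $\pp^s(T)$ and $\hom_R(T,Y)$ have no homotopy above
degree $2c$.

Regard $J\to X$ as a Poincar\'e object of the metabolic category of $\pp^s$.
The dual of the morphism $(J\to X)\to(P\to0)$ is a morphism
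$(T\to0)\to(J\to X)$. The form restricts on $T\to0$ to an element of
$\pi_{i+1}\pp^s(T)$, and this group is zero because $i\ge2c$. So we can do
surgery on this morphism \cite[\S1.1]{cdh3}. This leaves $(X,\varphi)$
unchanged and produces a new Lagrangian $J'\to X$ for $\pp^s$, where
\[
J_1={\rm fib}(J\to P),\qquad J'={\rm cofib}(T\to J_1).
\]
The nullhomotopies on $J$ and on $J'$ agree after restriction to $J_1$. Hence
the obstruction $o'$ for $J'$ restricts to $o|_{J_1}$, which is zero. It
follows that $o'$ comes from
$\pi_{i+1}\hom_R(\Sigma T,Y)=\pi_{i+2}\hom_R(T,Y)=0$. So the nullhomotopy on
$J'$ lifts to $\pp$. Nondegeneracy depends only on the duality, and thus $J'$
is a Lagrangian for $\pp$.
\end{proof}

\begin{thm}\label{invariance}
Under the assumption $(*)$, the map $\KU_i(R)\to\KU_i(R[t])$ is bijective for
$i\ge1$ in the symplectic case, and for $i\ge2$ in the orthogonal case.
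\end{thm}
\begin{proof}
For a functor $\mathcal F$ let $\mathrm N\mathcal F$ be the complement of the
direct summand $\mathcal F(R)$ in $\mathcal F(R[t])$. Since $R$ is regular,
$\mathrm NK=0$. By Theorem \ref{quoted}(i) and (ii) we get
$\mathrm N\KU_i\cong\mathrm NL_i(-,\pp)$ for $i\geq1$. For $i\ge2c$,
Proposition \ref{inj}, applied to $R[t]$, embeds this group in
$\mathrm NL_i(-,\pp^s)$, which is zero by Theorem \ref{quoted}(iii).
\end{proof}

\section{Finiteness properties}

We can now prove the main results. In the first one, $R$, $\ep$ and $\lam$ are
again as general as in section 1.

\begin{thm}\label{main}
Let $(R,\lam)$ be a form ring such that $R$ is finite over a finitely generated
subring of its centre, and let $m\ge1$. There is an integer $n_0$ such that the
following are equivalent.
\par {\rm (i)} $U^\ep_{2n}(R,\lam)$ is of type $F_m$ for all $n\ge n_0$.
\par {\rm (ii)} $U^\ep_{2n}(R,\lam)$ is of type $FP_m$ for some $n\ge n_0$.
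\par {\rm (iii)} The groups $\KU_1(R),\dots,\KU_m(R)$ are finitely generated.
\end{thm}
\begin{proof}
Clearly (i) implies (ii). We take $n_0\ge2m+u+4$. If (ii) holds, then $H_i(G_n)$
is finitely generated for $i\le m$, and (iii) follows from Theorem
\ref{mvdk}(iii).

Assume (iii). Then $H_i(G_\infty)$ is finitely generated for $i\le m$. For
large $n$ the group $H_1(G_n)$ is finitely generated, so $G_n$ is finitely
generated by Proposition \ref{gen}. Now apply Theorem \ref{step} for
$j=1,\dots,m-1$, and increase $n_0$ accordingly.
\end{proof}

\begin{thm}\label{poly}
Let $k$ be a finite field, or a ring $\mathcal O[1/\nu]$ with $k/2k$ reduced,
where $\mathcal O$ is the ring of integers of a number field and $\nu\ge1$. For
instance, $k$ may be $\z$. For all $m$ and $d$ there is an integer $n_0$ such
that
\[
\Spp_{2n}(k[t_1,\dots,t_d])\qquad\text{and}\qquad O_{2n}(k[t_1,\dots,t_d])
\]
are of type $F_m$ for all $n\ge n_0$.
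\end{thm}
\begin{proof}
Put $R=k[t_1,\dots,t_d]$. By Theorem \ref{main} it is enough to show that every
$\KU_i(R)$ is finitely generated. The groups $\Spp_{2n}(k)$ and $O_{2n}(k)$ are
finite or $S$-arithmetic, so they are of type $F_l$ for all $l$ \cite{bs}.
Hence every $\KU_i(k)$ is finitely generated. The polynomial rings over $k$ are
regular and satisfy $(*)$. By Theorem \ref{invariance} we have
$\KU_i(R)\cong\KU_i(k)$, except possibly for $i=1$ in the orthogonal case.

In that case we must show that $H_1(O_{2n}(R))$ is finitely generated for large
$n$. By Stavrova's theorem \cite{st}, $\Spin_{2n}(R)$ is generated by
$\Spin_{2n}(k)$ and the elementary subgroup. The former is finitely generated
and the latter is perfect, so $H_1(\Spin_{2n}(R))$ is finitely generated. The
image of $\Spin_{2n}(R)$ in $O_{2n}(R)$ is normal. It has finite index, because
the Dickson invariant takes values in $\z/2$ and the spinor norm takes values
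in the finite group $H^1_{\rm fppf}(R,\mu_2)=H^1_{\rm fppf}(k,\mu_2)$. The
assertion follows.
\end{proof}

\begin{rem}
The integer $n_0$ has to grow with $m$. Indeed $\Spp_{2n}(\mathbb F_q[t])$ is
not of type $F_n$ \cite{bkw}, and it is a retract of
$\Spp_{2n}(\mathbb F_q[t_1,\dots,t_d])$ for $d\ge1$. The value of $n_0$ given
by our proof is very large, and we do not determine the best one.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ab} Abramenko, P. Twin buildings and applications to $S$-arithmetic
groups. Lecture Notes in Math. 1641. Springer-Verlag, Berlin, 1996.

\bibitem{bau} Baumslag, G. A finitely presented metabelian group with a free
abelian derived group of infinite rank. Proc. Amer. Math. Soc. {\bf 35} (1972),
61--62.

\bibitem{bs} Borel, A.; Serre, J.-P. Cohomologie d'immeubles et de groupes
$S$-arithm\'etiques. Topology {\bf 15} (1976), 211--232.

\bibitem{bux} Bux, K.-U. Finiteness properties of soluble arithmetic groups
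over global function fields. Geom. Topol. {\bf 8} (2004), 611--644.

\bibitem{bkw} Bux, K.-U.; K\"ohl, R.; Witzel, S. Higher finiteness properties
of reductive arithmetic groups in positive characteristic: the rank theorem.
Ann. of Math. {\bf 177} (2013), 311--366.

\bibitem{bmw} Bux, K.-U.; Mohammadi, A.; Wortman, K. $SL_n(\z[t])$ is not
$FP_{n-1}$. Comment. Math. Helv. {\bf 85} (2010), 151--164.

\bibitem{cdh2} Calm\`es, B.; Dotto, E.; Harpaz, Y.; Hebestreit, F.; Land, M.;
Moi, K.; Nardin, D.; Nikolaus, T.; Steimle, W. Hermitian $K$-theory for stable
$\infty$-categories II: Cobordism categories and additivity.
{\tt arXiv:2009.07224}

\bibitem{cdh3} Calm\`es, B.; Dotto, E.; Harpaz, Y.; Hebestreit, F.; Land, M.;
Moi, K.; Nardin, D.; Nikolaus, T.; Steimle, W. Hermitian $K$-theory for stable
$\infty$-categories III: Grothendieck--Witt groups of rings.
{\tt arXiv:2009.07225}

\bibitem{chn} Calm\`es, B.; Harpaz, Y.; Nardin, D. A motivic spectrum
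representing hermitian $K$-theory. {\tt arXiv:2402.14136}

\bibitem{ch} Charney, R. A generalization of a theorem of Vogtmann.
J. Pure Appl. Algebra {\bf 44} (1987), 107--125.

\bibitem{geo} Geoghegan, R. Topological methods in group theory. Graduate Texts
in Math. 243. Springer, New York, 2008.

\bibitem{gk} Groves, J. R. J.; Kochloukova, D. H. Embedding properties of
metabelian Lie algebras and metabelian discrete groups. J. London Math. Soc.
{\bf 73} (2006), 475--492.

\bibitem{gmv} Grunewald, F.; Mennicke, J.; Vaserstein, L. On symplectic groups
over polynomial rings. Math. Z. {\bf 206} (1991), 35--56.

\bibitem{hs} Hebestreit, F.; Steimle, W. Stable moduli spaces of hermitian
forms. {\tt arXiv:2103.13911}

\bibitem{kar} Karoubi, M. P\'eriodicit\'e de la $K$-th\'eorie hermitienne.
Algebraic $K$-theory III, Lecture Notes in Math. 343 (1973), 301--411.

\bibitem{mvdk} Mirzaii, B.; Van der Kallen, W. Homology stability for unitary
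groups. Doc. Math. {\bf 7} (2002), 143--166. Our numbering refers to the arXiv
preprint of November 2001.

\bibitem{ns} Nesterenko, Yu. P.; Suslin, A. A. Homology of the full linear
group over a local ring, and Milnor's $K$-theory. Math. USSR Izv. {\bf 34}
(1990), 121--145.

\bibitem{rs} Rehmann, U.; Soul\'e, C. Finitely presented groups of matrices.
Algebraic $K$-theory (Evanston, 1976), Lecture Notes in Math. 551 (1976),
164--169.

\bibitem{st} Stavrova, A. Chevalley groups of polynomial rings over Dedekind
domains. J. Group Theory {\bf 23} (2020), 121--132.

\end{thebibliography}
\end{document}
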